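\documentclass{amsproc}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[UKenglish]{babel}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\newtheorem*{mainthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Fn}{\mathcal{F}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Ho}{\mathcal{H}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\br}[1]{\llbracket #1\rrbracket}
\DeclareMathOperator{\FT}{FT}
\DeclareMathOperator{\Hom}{Hom}
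\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Kh}{Kh}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Fib}{Fib}
\DeclareMathOperator{\id}{id}

\begin{document}
\title{Khovanov complexes of cable tangles and satellites of infinite rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hedden and Pinz\'on-Caicedo conjectured that the image of a non-constant satellite operator generates a subgroup of infinite rank in the smooth concordance group.
We prove this for every operator on whose image the Rasmussen invariant is not constant, with no further condition on the pattern.
The reason is that, for any pattern of winding number zero, the companion can be chosen to maximise or minimise the Rasmussen invariant of the satellite independently in any finite set of prime characteristics.
The proof exploits a cyclic symmetry in the Hochschild cohomology of Khovanov's arc algebras.
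\end{abstract}
\maketitle

\section{Introduction}

Cutting a framed knot $K\subset S^3$ open and replacing the resulting arc by $2r$ parallel copies produces its \emph{cable tangle} $T_K^{2r}$.
A satellite of winding number zero decomposes as
\[
P(K)=T_K^{2r}\cup T_P
\]
for some $r\geq1$ and some tangle $T_P$ that depends only on the pattern $P$.
The case $r=1$ is that of double tangles, where Zibrowius found a sharp contrast between knot Floer and Khovanov homology \cite{Zib}.
The Floer invariant of a double tangle has a distinguished component of slope $4\tau(K)$.
In Khovanov theory, the part of $2\tau(K)$ is taken by the invariant $\vartheta_c(K)$ of Lewark and Zibrowius \cite{LZ}, which depends on the characteristic $c$ of the ground field.

We show that this dependence on the characteristic can be controlled for every~$r$, and we apply it to a conjecture about satellite operators.

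\subsection{A brief review of satellite operators}
A pattern $P$ is an oriented knot in the solid torus.
It acts on the smooth concordance group $\Cc$ by $K\mapsto P(K)$, where $K$ carries its Seifert framing.
This operator has \emph{infinite rank} if its image generates a subgroup of infinite rank.

\begin{conjecture}[Hedden--Pinz\'on-Caicedo \cite{HP}]\label{conj:HP}
Every non-constant satellite operator has infinite rank.
\end{conjecture}

For non-zero winding number, this follows from signatures \cite{HP}.
For winding number zero, it is known for special classes of patterns.
Hedden and Kirk proved it for the Whitehead pattern \cite{HK}, and Hedden and Pinz\'on-Caicedo proved it under a condition on a rational linking number in the double branched cover \cite{HP}.
Further classes were treated using instanton homology \cite{DISST}, involutive Heegaard Floer homology \cite{DHMS} and $L^2$-signatures \cite{CHL}.

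\subsection{A brief review of the invariants $s_p^\pm(P)$}
Write $s_p$ for the Rasmussen invariant over $\F_p$ and $s_0$ for the one over $\Q$ \cite{Ras,MTV,LS}.
These are homomorphisms $\Cc\to2\Z$, and for a fixed knot $s_p=s_0$ for all but finitely many $p$ \cite{Sch}.
For a framed knot $K$, we form $P(K)$ using the given framing.
We write $K[t]$ for $K$ with its framing raised by $t$, and $U$ for the $0$-framed unknot.
The next statement is essentially contained in \cite{LN,MMSW}. We reprove it in Section~\ref{sec:main}.

\begin{proposition}\label{prop:extremes}
Let $P$ be a pattern of winding number zero and $p$ a prime.
As $K$ ranges over all framed knots, $s_p(P(K))$ has a maximum $s_p^+(P)$ and a minimum $s_p^-(P)$.
Moreover, $s_p(P(U[\mp t]))=s_p^\pm(P)$ for all $t\gg0$.
\end{proposition}

\subsection{The Main Theorem}
The two extreme values can be attained by untwisted satellites, and the choice between them can be made separately in each characteristic.

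\begin{mainthm}
Let $P$ be any pattern of winding number zero, and let $S_+$ and $S_-$ be disjoint finite sets of primes.
Then there is a Seifert-framed knot $K$ with
\[
s_p(P(K))=
\begin{cases}
s_p^+(P)&\text{for all }p\in S_+,\\
s_p^-(P)&\text{for all }p\in S_-.
\end{cases}
\]
One can take $K=T_{n,kn+1}\,\#\,{-T_{n-1,k'(n-1)+1}}$ for suitable $n$, $k$ and $k'$.
\end{mainthm}

\begin{example}
The positive Whitehead pattern $W$ has $s_p^+(W)=2$ and $s_p^-(W)=0$.
This is the case $r=1$, which bears on a question of Lipshitz and Sarkar about the joint values of the $s_p$ \cite{LS}.
The knots $T_{2,3}$ and $T_{3,4}$ exhibit the dependence on $p$ for $p=2$ and $3$ \cite{LZ}, and Sch\"utz suggested that $T_{p,p+1}$ should do so in general \cite{Sch}.
Our choice of companions is guided by these examples.
The point of the Main Theorem is that the pattern is arbitrary, so that neither $\vartheta_c$ nor the multicurves of four-ended tangles are available.
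\end{example}

Here is the mechanism.
The knot $T_{n,kn+1}$ arises from an unknot that passes $n$ times through a region with $k$ full twists.
As $k\to\infty$, the complex of its cable tangle converges to a Hochschild complex of an arc algebra.
The infinite tail of this complex is governed by finitely many periodicity operators.
If a large power of $p$ divides $n$, the cyclic symmetry of the $n$ passes makes all these operators nilpotent on the part of the complex that matters.
As a result, in characteristic $p$ one can remove the $n$ passes from the twist region, or add them to it, at a cost that does not depend on $k$.

\subsection{Consequences and questions: infinite rank}
Let $\Cc_0\subset\Cc$ be the subgroup generated by all quasipositive knots and all alternating knots.

\begin{theorem}\label{thm:rank}
Let $P$ be a pattern of winding number zero.
Suppose that $s_0(P(K))$ does not take the same value for all framed knots $K$.
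Then $P$ has infinite rank.
In fact, its image generates a subgroup of infinite rank in $\Cc/\Cc_0$.
\end{theorem}

Together with the case of non-zero winding number, this proves Conjecture~\ref{conj:HP} for every operator on whose image $s_0$ is not constant.
The hypothesis can be verified by computing $s_0$ for two twisted copies $P(U[t])$ of the pattern, and it is preserved when the pattern is twisted.

\begin{corollary}\label{cor:qp}
Let $P$ be a pattern of winding number zero such that $P(U)$ is slice.
If $P(K)$ is quasipositive and not slice for some framed knot $K$, then $P$ and all its twists have infinite rank, even modulo $\Cc_0$.
\end{corollary}

For example, this applies to all iterates of the Whitehead pattern, since the iterated doubles of $T_{2,3}$ are quasipositive and not slice \cite{Rud}.
We do not prove Conjecture~\ref{conj:HP} in full: the method says nothing about patterns with $s_p^+(P)=s_p^-(P)$ for all $p$.
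It also does not prescribe $s_0(P(K))$.

\begin{question}
Does the Main Theorem remain true if $S_+$ or $S_-$ is allowed to contain $0$?
Can the values between $s_p^-(P)$ and $s_p^+(P)$ also be prescribed independently?
\end{question}

\subsection*{Outline of the paper}
Section~\ref{sec:review} fixes conventions and recalls a theorem of Ren on torus links, which is our only input beyond the standard formalism of Khovanov homology.
In Section~\ref{sec:HH}, we construct the periodicity operators and prove the nilpotence statement.
Section~\ref{sec:main} contains the proof of the Main Theorem, and Section~\ref{sec:rank} its consequences.

The description of infinite twists by Hochschild homology is due to Rozansky \cite{Roz} and Willis \cite{Wil}, and its use for Rasmussen invariants to Manolescu, Marengon, Sarkar and Willis \cite{MMSW}.
The maps in Proposition~\ref{prop:eigen} are versions of the eigenmaps of Elias and Hogancamp \cite{EH}.
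Taking cones on Hochschild classes is a standard device from the theory of support varieties \cite{SS}.

\section{Review and conventions}\label{sec:review}

Fix a prime $p$, and set $R=\F_p[H]$ and $A=R[x]/(x^2-Hx)$.

\subsection{Complexes of framed tangles}
We use Bar-Natan's category of crossingless tangles and dotted cobordisms over $R$, in which a circle evaluates to $A$ \cite{BN}.
Bidegrees $(h,q)$ consist of the homological and the quantum degree.
Dots and $H$ have $q=-2$, and a saddle has $q=-1$.
Let $\K(n)$ be the homotopy category of bounded above complexes, finite in each degree, of crossingless tangles with $n$ upper and $n$ lower ends.
We write $X\cdot Y$ for $X$ stacked on top of $Y$, $X\otimes Y$ for juxtaposition, $\one$ for the trivial tangle and $\Ho$ for homology.
The group $\Hom(X,Y)$ contains the homotopy classes of chain maps of all bidegrees.
If $\widehat X$ is the closure of $X\in\K(n)$, then
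\begin{equation}\label{eq:closure}
\Hom(\one,X)\cong\Ho(\widehat X),
\end{equation}
where a map of bidegree $(h,q)$ corresponds to a class of bidegree $(h,q+n)$.

We define the complex $\br{T}$ of a diagram by placing the two resolutions of each crossing in bidegrees $(-\frac12,-\frac12)$ and $(\frac12,\frac12)$.
It is an invariant of the blackboard-framed tangle, and we often just write $T$ for it.
A positive kink shifts it by $(-\frac12,-\frac32)$.
For an oriented diagram of writhe zero, it is the usual complex.
If $D$ is a diagram of writhe zero of a knot $J$, then $s_p(J)+1$ is the largest quantum degree of a homogeneous non-torsion class in $\Ho^0\br{D}$.
A dot $x$ on one side of a crossing is homotopic to $H-x$ on the other side.

\subsection{Arc algebras}
A \emph{matching} is a crossingless tangle with $2N$ upper ends, no lower ends and no circles.
Its reflection is denoted by $a^\dagger$.
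Tangles of the form $a\cdot b^\dagger$ are called \emph{split}.
Khovanov's arc algebra $\A_N$ and the complex of bimodules associated with $X\in\K(2N)$ are
\[
\A_N=\bigoplus_{a,b}\br{a^\dagger\cdot b},
\qquad
\Fn(X)=\bigoplus_{a,b}\br{a^\dagger\cdot X\cdot b},
\]
both with $q$ lowered by $N$ \cite{Kho}.
There is an idempotent $e_a\in\A_N$ for every matching~$a$, and the dots at the $2N$ ends are central.
The functor $\Fn$ turns stacking into the derived tensor product over $\A_N$.
It sends $a\cdot b^\dagger$ to a shift of the projective bimodule $\A_Ne_a\otimes_Re_b\A_N$, and it is bijective on morphisms out of split tangles.
We use it to identify the complexes of split tangles in $\K(2N)$ with the bounded above derived category of finitely generated graded bimodules.
A bimodule complex is \emph{perfect} if it corresponds to a bounded complex of split tangles.

Let $\Pi_N$ be the complex of split tangles given by a projective resolution of the bimodule $\A_N$, and let $\varepsilon\colon\Pi_N\to\one$ be the augmentation.
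The ring
\[
\End(\Pi_N)=\Hom(\Pi_N,\one)=\HH^*(\A_N)
\]
is graded commutative.
It acts by natural transformations on the derived category of bimodules, from the left and from the right.

\begin{lemma}\label{lem:rigid}
Let $e$ be a sum of distinct idempotents $e_a$.
A graded $R$-algebra endomorphism $\phi$ of $e\A_Ne$ that fixes these idempotents and all dots is inner.
\end{lemma}

\begin{proof}
As a module over the dots, $e_a\A_Ne_b$ is generated by the element $1_{ab}$ that labels every circle by $1$, and this element spans the top degree.
So $\phi(1_{ab})=c_{ab}1_{ab}$ for some $c_{ab}\in\F_p$, with $c_{aa}=1$.
The product $1_{ab}1_{bc}$ is a polynomial in the dots times $1_{ac}$.
It is non-zero, because merges and splits are injective on the part where all dots act as $H$.
Hence $c_{ab}c_{bc}=c_{ac}$, and $\phi$ is conjugation by $\sum_ac_{ab}e_a$ for any fixed~$b$.
\end{proof}

\subsection{Inverting $H$}\label{subsec:lee}
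After inverting $H$, the dots $x/H$ at the $2N$ ends are commuting idempotents.
They split $\one$ into summands $\one_c$ indexed by colourings $c\in\{0,H\}^{2N}$.
Call $c$ \emph{balanced} if it is constant on the arcs of some matching.

\begin{lemma}\label{lem:lee}
Let $X\in\K(2N)$ with $\Fn(X)$ acyclic.
After inverting $H$, $X\cdot\one_c$ is contractible for every balanced $c$, and $\varepsilon$ identifies $\Pi_N$ with the sum of the balanced $\one_c$.
In particular, every element of $\HH^{h}(\A_N)$ with $h>0$ is killed by a power of~$H$.
\end{lemma}

\begin{proof}
For a matching $b$, the complex $X\cdot b$ corresponds to a bounded above acyclic complex of projective modules, so it is contractible.
The saddles $\one\to b\cdot b^\dagger\to\one$ compose to $\prod(x_i+x_j-H)$, where the product runs over the arcs $ij$ of $b$.
This is invertible on $\one_c$ if $c$ is constant on these arcs.
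So $X\cdot\one_c$ is a summand of the contractible complex $X\cdot b\cdot b^\dagger$.
Now apply this to $X=\Cone(\varepsilon)$, and note that a split tangle has no unbalanced summands.
\end{proof}

We also use the standard description of Lee homology \cite{Ras,MTV}.
For a link diagram $D$, the module $\Ho\br{D}[H^{-1}]$ is a sum of rank one summands indexed by the orientations of $D$.
These are the joint eigenspaces of the dots.
An orientation induces a balanced colouring along a segment transverse to $D$ if and only if its algebraic intersection number with the segment is zero.
The \emph{support} of a class is the set of orientations at which it has a non-zero component.
A saddle that merges two components is an isomorphism on the summands of those orientations that extend over it, and it is zero on the others.

\subsection{Full twists}
Let $\FT_n$ be the right-handed full twist on $n$ strands, with one positive kink added to each strand.
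Up to framed isotopy, it commutes with braids, it satisfies $\FT_n\cdot\cup=\cup\cdot\FT_{n-2}$ for every cup $\cup$, and its $m$-parallel is $\FT_{mn}$.
Its trivial resolution, after removing the kinks, lies in bidegree $(-\frac{n^2}2,-\frac{n^2}2-n)$.
The \emph{through-degree} of a crossingless tangle is the number of its arcs that join top to bottom.
The following estimate goes back to \cite{Sto,Roz,Wil}.

\begin{lemma}\label{lem:through}
$\FT_{2N}^k$ is homotopy equivalent to a complex whose terms in homological degrees greater than $-2k$ are split.
\end{lemma}

\begin{proof}
We claim that $\FT_n$ is equivalent to a complex whose terms of through-degree $t$ lie in degrees at most $-t^2/2$.
Write $\FT_n=J_n\cdot(\FT_{n-1}\otimes\one)$, where in $J_n$ the last strand encircles the others and has a kink.
Let $D$ be a term of $\FT_{n-1}$ of through-degree $t$, and factor it as $D'\cdot D''$ through $t$ points.
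Then
\[
J_n\cdot(D\otimes\one)\simeq(D'\otimes\one)\cdot J_{t+1}\cdot(D''\otimes\one).
\]
The trivial resolution of $J_{t+1}$ lies in degree $-t-\frac12$.
All other resolutions have through-degree at most $t-1$ and degree at most $t-\frac12$.
Since $-\frac{t^2}2\mp t-\frac12=-\frac{(t\pm1)^2}2$, the claim follows by induction.

For $n=2N$, we likewise have $\FT_{2N}\cdot D\simeq D'\cdot\FT_t\cdot D''$.
So multiplication by $\FT_{2N}$ keeps split terms split, and it lowers the degree of the non-split terms by at least~$2$.
\end{proof}

\begin{theorem}[{Ren \cite[Theorem~2.1]{Ren}}]\label{thm:ren}
Let $n=a+b$ with $a\geq b\geq0$, and consider the Khovanov homology of the positive torus link $T_{n,n}$ with its usual bigrading.
\begin{enumerate}
\item $\Kh^{h,q}(T_{n,n})=0$ if $2(a+1)(b-1)<h\leq2ab$ and $q-h<n^2-2a$.
\item If $b>0$, the saddle cobordism $T_{n-2,n-2}\sqcup U\to T_{n,n}$ induces an isomorphism onto $\Kh^{2ab,\,2ab+n^2-2a}(T_{n,n})$ from the corresponding bidegree of $\Kh(T_{n-2,n-2}\sqcup U)$.
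\end{enumerate}
\end{theorem}

By induction on $b$, starting from the positive diagram for $b=0$, the group in~(2) is infinite cyclic.
The bound in (1) is non-decreasing in $h$, so by universal coefficients the same statements hold over $\F_p$.

\section{Computations in Hochschild cohomology}\label{sec:HH}

An \emph{annular diagram} is a link diagram in an annulus with a fixed radial ray.
If an annular diagram $L$ meets the ray in $2N$ points, let $\br{L}_\infty$ be the complex obtained by inserting $\Pi_N$ along the ray.
The support of a class in $\Ho\br{L}_\infty$ is that of its image under~$\varepsilon$.
Let $B_{n,t}$ be the closure of $\sigma_1\cdots\sigma_{n-1}$ in the annulus, with kinks added so that its framing is $t$.
Let $B_{n,t}^{2r}$ be its $2r$-parallel.
We call an orientation of a $2r$-parallel \emph{balanced} if $r$ components run in each direction.

This section is devoted to the following theorem.
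It provides a class that behaves as if $B_{n,t}^{2r}$ bounded $2r$ disjoint discs.

\begin{theorem}\label{thm:discs}
Suppose $n$ is divisible by a power of $p$ that exceeds $2r^2$.
Let $L$ be a possibly empty annular diagram that meets the ray in an even number of points, and let $z\in\Ho\br{L}_\infty$ have bidegree $(h,q)$.
Draw $B_{n,t}^{2r}$ concentrically around $L$.
Then for all $t\ll0$ there is a class
\[
z'\in\Ho\br{L\sqcup B_{n,t}^{2r}}_\infty
\]
of bidegree $(h,q+2r)$ whose support contains $(o,o')$ for every $o$ in the support of $z$ and every balanced orientation $o'$ of $B_{n,t}^{2r}$.
\end{theorem}

\subsection{Periodicity operators}
Set $d_j=(2j^2,\,2j^2+2j)$.

\begin{proposition}\label{prop:eigen}
There are maps $\alpha_j\colon\FT_{2N}\to\one$ of bidegree $d_j$, for $0\leq j\leq N$, with the following properties.
\begin{enumerate}
\item For a braid $\beta$ and an equivalence $\beta\cdot\FT_{2N}\simeq\FT_{2N}\cdot\beta$, the maps $\beta\cdot\alpha_j$ and $\alpha_j\cdot\beta$ agree up to a non-zero scalar.
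\item $\Fn(\alpha_0)$ is a quasi-isomorphism.
\item $\Cone(\alpha_1)\cdots\Cone(\alpha_N)$ is equivalent to a bounded complex of split tangles.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $n=2N$, $a=N+j$ and $b=N-j$.
By \eqref{eq:closure} and mirror duality, $\Hom(\FT_n,\one)$ computed modulo $H$ is dual to $\Kh(T_{n,n};\F_p)$.
Here $(h,q)$ corresponds to $(\frac{n^2}2-h,\frac{3n^2}2-n-q)$, so $d_j$ corresponds to $(2ab,2ab+n^2-2a)$.
By Theorem~\ref{thm:ren}, the group modulo $H$ is one-dimensional in bidegree $d_j$, and it vanishes for $h\in\{2j^2,2j^2+1\}$ and $q\geq2j^2+2j+2$.
By the long exact sequence for multiplication by $H$ and descending induction on $q$, the same is true over~$R$, and reduction modulo $H$ is an isomorphism in bidegree~$d_j$.
Let $\alpha_j$ be a generator.
Since braids are invertible, $\Hom(\beta\cdot\FT_n,\beta)$ is also one-dimensional in bidegree $d_j$.
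This proves~(1).

Now let $j<N$, and let $\cup$ be a cup.
The map $\alpha\mapsto\alpha\cdot\cup$ is dual, modulo $H$, to the saddle map of Theorem~\ref{thm:ren}.
So $\alpha_j\cdot\cup\neq0$ for one position of the cup.
By~(1), this holds for every position, since any two positions differ by a braid.
The map $\alpha_j\cdot\cup$ lies in
\[
\Hom(\cup\cdot\FT_{n-2},\cup)\cong\Hom(\FT_{n-2},\one)\oplus x\Hom(\FT_{n-2},\one),
\]
where $x$ is a dot on the cup.
By the first paragraph, the second summand vanishes in bidegree $d_j$, and the first is spanned by $\cup\cdot\alpha_j$.
Hence $\Cone(\alpha_j)\cdot\cup\simeq\cup\cdot\Cone(\alpha_j)$.

For $j=N$, the map $\alpha_N$ is a non-zero multiple of the projection onto the trivial resolution.
So its cone is equivalent to a bounded complex of tangles of through-degree less than $2N$, and it is zero if $N=0$.
Moving cups past the cone one at a time, we conclude the following.
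If $D$ has through-degree $2j$, then $\Cone(\alpha_j)\cdot D$ is equivalent to a bounded complex of tangles of through-degree less than~$2j$.
For $j=0$, this gives~(2).
Applying it for $j=N,\dots,1$ in turn gives~(3).
\end{proof}

We define the \emph{periodicity operators} by
\[
u_j=\Fn(\alpha_j)\circ\Fn(\alpha_0)^{-1}\in\HH^{d_j}(\A_N)\qquad(1\leq j\leq N).
\]
By Proposition~\ref{prop:eigen}, they have two properties:
\begin{itemize}
\item[(P1)] $\Cone(u_1)\otimes_{\A_N}\cdots\otimes_{\A_N}\Cone(u_N)$ is perfect.
\item[(P2)] For a braid $\beta$, the left and right actions of $u_j$ on $\Fn(\beta)$ agree up to a non-zero scalar.
\end{itemize}

Since $\Fn(\alpha_0)$ is a quasi-isomorphism, there is also a map $\iota_k\colon\Pi_N\to\FT_{2N}^k$ whose composition with $\alpha_0^k\colon\FT^k_{2N}\to\one$ is $\varepsilon$.

\begin{lemma}\label{lem:approx}
Up to homotopy equivalence, the identity of $\Cone(\iota_k)$ is homotopic to a map that vanishes in homological degrees greater than $-2k$.
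\end{lemma}

\begin{proof}
By Lemma~\ref{lem:through}, we may assume that the cone is split in these degrees.
Its image under $\Fn$ is acyclic and bounded above, and it is projective in these degrees.
So a contracting homotopy can be constructed there, starting at the top.
Its components are maps out of split tangles, so they come from cobordisms and satisfy the same identities.
\end{proof}

\begin{lemma}\label{lem:slope}
Let $E=\HH^*(\A_r/H)$.
Every element of $E$ of bidegree $d_j$ with $j>r$ is nilpotent.
\end{lemma}

\begin{proof}
Let $\lambda(h,q)=(r+1)h-rq$, so that $\lambda(d_j)=2j(j-r)$.
It suffices to show that $\lambda$ is bounded above on $E$.
Work modulo $H$, and set
\[
M_i=\Ext^*\bigl(\Cone(u_1)\otimes_{\A_r}\cdots\otimes_{\A_r}\Cone(u_i),\ \A_r\bigr).
\]
Then $M_0=E$, and $M_r$ is finite-dimensional by (P1).
Up to a shift, $M_{i-1}/u_iM_{i-1}$ embeds in $M_i$.
The module $M_{i-1}$ is bounded below in $h$, and $u_i$ raises $h$ and has $\lambda(d_i)\leq0$.
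So an upper bound for $\lambda$ on $M_i$ yields one on $M_{i-1}$.
\end{proof}

\subsection{The cyclic symmetry}
Let $N=m+rn$, $\A=\A_N$ and $\Lambda=\A_r^{\otimes n}$.
We group the $2N$ ends into $2m$ initial ends followed by $n$ bundles of $2r$ ends.
Let $\beta$ be the $2r$-parallel of $\sigma_1\cdots\sigma_{n-1}$, and let $\tau$ be the corresponding cyclic permutation of the factors of~$\Lambda$.
For a matching $a$ of the first $2m$ ends, let $e(a)$ be the sum of the idempotents of all matchings $a\otimes b_1\otimes\dots\otimes b_n$.
Then $e(a)\A e(a)=\End(a)\otimes\Lambda$, where $\End(a)=A^{\otimes m}$ is generated by dots.

Let $Y\in\K(2r)$ be obtained from $\Pi_r^{\otimes n}\cdot\beta$ by closing up all bundles except the last one.
It is a complex of split tangles.
Acting on $\Pi_r^{\otimes n}$ gives a ring homomorphism $\mu\colon\HH^*(\Lambda)\to\End(Y)$.

\begin{lemma}\label{lem:cyclic}
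\begin{enumerate}
\item As a complex of $(\A,e(a)\A e(a))$-bimodules, $\Fn(\one\otimes\beta)e(a)$ is quasi-isomorphic to $\A e(a)$ with its right action twisted by $\tau$.
\item $Y\simeq\Pi_r$. Modulo $H$, the map $\mu$ becomes the multiplication $\bar\mu\colon E^{\otimes n}\to E$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The tangle $\beta\cdot(b_1\otimes\dots\otimes b_n)$ is framed isotopic to the cyclically permuted matching.
So the homology of $\Fn(\one\otimes\beta)e(a)$ lies in degree $0$, and as a left module it is $\A e(a)$.
The right action is then given by a graded endomorphism of $e(a)\A e(a)$ that agrees with $\tau$ on idempotents.
It also agrees with $\tau$ on dots, because each strand of $\beta$ passes through an even number of crossings.
Now apply Lemma~\ref{lem:rigid}.

(2) Let $e$ be the idempotent $e(a)$ for $m=0$, and let $\mathbf{P}=\Fn(\Pi_r)$.
The complex $\Fn(Y)$ is the tensor product of $\mathbf{P}^{\otimes n}$ with $e\Fn(\beta)e$ over all actions of $\A_r$ except the two at the open ends.
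By~(1), we may replace $e\Fn(\beta)e$ by $\Lambda$ twisted by $\tau$.
As $\tau$ is an $n$-cycle, the result is $\mathbf{P}\otimes_{\A_r}\cdots\otimes_{\A_r}\mathbf{P}$.
This is a projective resolution of $\A_r$, and a Hochschild class acting on any one factor induces that same class.
The same computation applies modulo $H$, where $\HH^*(\Lambda/H)=E^{\otimes n}$.
\end{proof}

Now suppose that $n$ and $L$ are as in Theorem~\ref{thm:discs}, and that $L$ meets the ray in $2m$ points.
Define an exact functor
\[
\Psi\colon\K(2N)\to\K(2r)
\]
as follows: insert a complex along the ray of $L\sqcup B_{n,n-1}^{2r}$, and cut the outermost bundle open next to the ray.
The functor $\Psi$ preserves boundedness.
For $X\in\K(2m)$, we have
\[
\Psi(X\otimes\Pi_r^{\otimes n})=\br{L}_X\otimes Y,
\]
where $\br{L}_X$ is the complex of $L$ with $X$ inserted.

The operators $u_j\in\HH^*(\A)$ act from the left on every complex $G$ of split tangles, and hence on $\Psi(G)$.
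Call $G$ \emph{quiet} if each of $u_1,\dots,u_N$ acts nilpotently on $\Psi(G)$.
By naturality, if two terms of an exact triangle are quiet, then so is the third.

\begin{proposition}\label{prop:quiet}
If $X\in\K(2m)$ is a bounded complex of split tangles, then $X\otimes\Pi_r^{\otimes n}$ is quiet.
\end{proposition}

\begin{proof}
We may assume that $X=a\cdot b^\dagger$.
Write $e=e(a)$ and fix $j$.
Up to a shift, $G=X\otimes\Pi_r^{\otimes n}$ corresponds to $\A e\otimes^{\mathbf L}_\Lambda e(b)\A$.
Since $\A e$ is projective as a left module,
\[
\Ext^*_{\A\otimes\Lambda^{\mathrm{op}}}(\A e,\A e)\cong\HH^*(\Lambda,e\A e)=\End(a)\otimes\HH^*(\Lambda).
\]
So the left action of $u_j$ on $\A e$ equals the right action of a unique element $v$ of this ring, of bidegree $d_j$.
It follows that $u_j$ acts on $\Psi(G)=\br{L}_X\otimes Y$ through
\[
w=(\id\otimes\mu)(v)\in\End(a)\otimes\HH^*(\A_r).
\]
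We must show that $w$ is nilpotent.
Let $\bar v\in E^{\otimes n}$ be the reduction of $v$ modulo $H$ and the dots on $a$.

\emph{Step 1: $v$ is an eigenvector of $\tau$.}
Consider the left action of $u_j$ on $\Fn(\one\otimes\beta)\otimes_{\A}\A e$.
By (P2), it is a non-zero multiple of the action of $u_j$ on the second factor, which is the right action of $v$.
By Lemma~\ref{lem:cyclic}(1), it is also the right action of $\tau^{\pm1}(v)$, and the right action on this bimodule is faithful.
So $\tau(\bar v)=\chi\bar v$ for some $\chi\in\F_p^\times$.

\emph{Step 2: $\bar\mu(\bar v)$ is nilpotent.}
For $j>r$, this is Lemma~\ref{lem:slope}.
For $j\leq r$, we show that $\bar\mu(\bar v)=0$.
As $E$ is graded commutative, $\bar\mu\circ\tau=\bar\mu$.
This settles the case $\chi\neq1$, so suppose that $\bar v$ is invariant.
Choose a homogeneous basis of $E$.
Then $\tau$ permutes the basis tensors of $E^{\otimes n}$ up to sign, and $\bar v$ is a linear combination of sums
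\[
y+\tau y+\dots+\tau^{\ell-1}y,
\]
where $y$ is a basis tensor of homological degree $2j^2$ whose orbit has length $\ell$.
Such a tensor is an $(n/\ell)$-fold repetition of a shorter one, so $n/\ell$ divides $2j^2$.
But $n$ is divisible by a power of $p$ greater than $2j^2$.
Hence $p$ divides $\ell$, and $\bar\mu$ sends the sum to $\ell\bar\mu(y)=0$.

\emph{Step 3: $w$ is nilpotent.}
Dots are nilpotent modulo $H$, so by Step~2 the reduction of $w$ modulo $H$ is nilpotent.
Thus $w^i=Hg$ for some $i\geq1$ and some $g$ of positive homological degree.
By Lemma~\ref{lem:lee}, $H^\nu g=0$ for some $\nu\geq1$.
Therefore $w^{i\nu}=H^\nu g^\nu=0$.
\end{proof}

\begin{lemma}\label{lem:bounded}
If $G$ is quiet and $g\colon G\to\Pi_N$ is any map, then $\Psi(g)$ factors through a bounded complex.
\end{lemma}

\begin{proof}
For a Hochschild class $u$, let $\Fib(u)\to\A$ be its fibre, a shift of $\Cone(u)$.
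Set $G_0=G$.
Given a quiet complex $G_{j-1}$, choose $i_j\geq1$ such that $u_j^{i_j}$ acts as zero on $\Psi(G_{j-1})$, and set $G_j=\Fib(u_j^{i_j})\otimes^{\mathbf L}_\A G_{j-1}$.
Then $G_j$ is quiet, and $\Psi(G_j)\to\Psi(G_{j-1})$ has a section.
So $\Psi(G_N)\to\Psi(G)$ has a section.

We have $G_N=Q\otimes^{\mathbf L}_\A G$, where $Q$ is the tensor product of the $N$ fibres.
Each $\Fib(u_j^{i_j})$ is an iterated extension of shifts of $\Cone(u_j)$.
Moreover, $\Cone(u_j)$ and $\Cone(u_{j'})$ may be tensored in the order used in (P1), by running the construction for $j=N,\dots,1$ instead.
With this order, $Q$ is perfect.
Finally, the composition $Q\otimes^{\mathbf L}_\A G\to G\to\A$ equals $Q\otimes^{\mathbf L}_\A G\to Q\to\A$.
Hence $\Psi(g)$ factors through $\Psi(Q)$, which is bounded.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:discs}]
A cycle representing $z$ lies in $\br{L}_X$, where $X\subset\Pi_m$ is the bounded subcomplex of all terms above some homological degree.
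Set $G=X\otimes\Pi_r^{\otimes n}$.
The map $\varepsilon\otimes\dots\otimes\varepsilon\colon G\to\one$ lifts to a map $g\colon G\to\Pi_N$.
Consider the composition
\[
\phi\colon\Pi_r\simeq Y\xrightarrow{\ z\otimes\id\ }\br{L}_X\otimes Y=\Psi(G)\xrightarrow{\ \Psi(g)\ }\Psi(\Pi_N).
\]
It has bidegree $(h,q)$.
By Proposition~\ref{prop:quiet} and Lemma~\ref{lem:bounded}, it factors through a bounded complex.
By Lemma~\ref{lem:approx}, for $k\gg0$ any map of the relevant bidegree from $\Cone(\iota_k)$ to this bounded complex is null-homotopic.
Hence $\phi\simeq\phi'\circ\iota_k$ for some map $\phi'\colon\FT_{2r}^k\to\Psi(\Pi_N)$.

Inserting $\FT_{2r}^{-k}$ into a $2r$-parallel lowers the framing by $k$.
So by \eqref{eq:closure}, $\phi'$ is a class
\[
z'\in\Ho\br{L\sqcup B^{2r}_{n,t}}_\infty,\qquad t=n-1-k,
\]
of bidegree $(h,q+2r)$.

To find its support, invert $H$.
We have $\Psi(\one)=\br{L}\otimes\br{T}$, where $T$ is the parallel $B^{2r}_{n,n-1}$ cut open.
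Let $o$ lie in the support of $z$.
Let $\pi$ be $\Psi(\varepsilon)$ followed by the projection of $\br{L}$ onto the summand of $o$.
Let $o'$ be balanced, and let $c$ be the balanced colouring that it induces on the lower ends.
The component of $z'$ at $(o,o')$ is $(\pi\phi')\cdot\one_c$, so it suffices to show that $(\pi\phi)\cdot\one_c\neq0$.
This map is the product of the $o$-component of $z$ with the map $Y\cdot\one_c\to\br{T}\cdot\one_c$ induced by $\varepsilon^{\otimes n}$.
The colouring $c$ propagates along the strands of $T$, so it is balanced on each of the $n$ bundles.
By Lemma~\ref{lem:lee}, the map $Y\cdot\one_c\to\br{T}\cdot\one_c$ is therefore an equivalence, and $Y\cdot\one_c\simeq\one_c$ is not contractible.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:main}

Let $P$ be a pattern of winding number zero.
Present it as the closure of an oriented tangle diagram on $2r$ strands with writhe zero.
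We draw $P(K)$ by inserting this diagram into the $2r$-parallel of a blackboard-framed diagram of $K$.
Each crossing of $K$ contributes zero to the writhe, so $\br{P(K)}$ is the usual complex of the knot $P(K)$.

For a framed knot $C$ in the standard solid torus, let $C_k\subset S^3$ be the framed knot obtained by $k$ right-handed full twists along a meridian disc.
If $C$ has winding number $n$, this raises the framing by $kn^2$.
A diagram of $P(C_k)$ is obtained from the annular diagram of $P(C)$ by inserting $\FT^k$ along the ray.

\begin{lemma}\label{lem:twist}
If $K'$ is obtained from a framed knot $K$ by a right-handed full twist along an unknot in its complement, then $s_p(P(K'))\leq s_p(P(K))$.
\end{lemma}

\begin{proof}
The diagrams differ by a full twist on a bundle of strands with algebraic intersection number zero.
So $\alpha_0$ induces a map $\br{P(K')}\to\br{P(K)}$ of bidegree $(0,0)$.
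By Proposition~\ref{prop:eigen}(2) and Lemma~\ref{lem:lee}, it is an isomorphism on homology after inverting~$H$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:extremes}]
The pattern bounds a surface in the solid torus, so the genus of $P(K)$ is bounded, and hence so is $s_p(P(K))$.
A crossing change in either direction is a right-handed twist along a suitable crossing circle.
Raising the framing by one is a right-handed twist along a meridian.
So for any framed knot $K$ and $t\gg0$, right-handed twists lead from $U[-t]$ to $K$ and from $K$ to $U[t]$.
Now apply Lemma~\ref{lem:twist} to knots $K$ that realise the maximum and the minimum.
\end{proof}

\begin{lemma}\label{lem:one}
If $C$ has winding number one, then $s_p(P(C_k))=s_p^-(P)$ for $k\gg0$.
\end{lemma}

\begin{proof}
The knot $C$ is obtained from the core of the solid torus by finitely many crossing changes inside the solid torus.
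As in the previous proof, there is a constant $c$ such that, for every $k$, right-handed twists lead from $U[k-c]$ to $C_k$.
\end{proof}

\begin{lemma}\label{lem:stable}
For $k\gg0$, the number $s_p(P(C_k))+1$ is the largest quantum degree of a homogeneous class in $\Ho^0\br{P(C)}_\infty$ with non-empty support.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:approx}, $\iota_k$ induces an isomorphism $\Ho^0\br{P(C)}_\infty\cong\Ho^0\br{P(C_k)}$ for $k\gg0$.
By Lemma~\ref{lem:lee}, a class is non-torsion if and only if its support is non-empty.
\end{proof}

Let $T(n,k,t)=(B_{n,t})_k$.
This is the torus knot $T_{n,kn+1}$ with framing $kn^2+t$.
The next proposition says that, in characteristic $p$, the twisting has no effect on a lower bound when $n\equiv0$, and that it acts like twisting a single strand when $n\equiv1$.

\begin{proposition}\label{prop:congruence}
Let $p^i>2r^2$ and $n\geq3$.
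\begin{enumerate}
\item If $n\equiv0\pmod{p^i}$, then for all $t\ll0$ we have
\[
s_p\bigl(P(K\,\#\,T(n,k,t))\bigr)\geq s_p(P(K))
\]
for all $k\geq0$, all framed knots $K$ and all patterns $P$ of winding number zero on $2r$ strands.
The bound on $t$ depends only on $p$, $r$ and $n$.
\item If $n\equiv1\pmod{p^i}$, then for every $t$ we have $s_p(P(T(n,k,t)))=s_p^-(P)$ for all $k\gg0$.
\end{enumerate}
\end{proposition}

\begin{proof}
We begin with an observation.
Let $J'$ be the planar band sum of two disjoint diagrams $J$ and $J_1$, where $J_1$ is a knot.
Then $2r$ nested saddles lead from the union of $P(J)$ and the $2r$-parallel of $J_1$ to $P(J')$.
Each of them merges two components, and together they induce a map of bidegree $(0,-2r)$.
For every orientation $o$ of $P(J)$, exactly one orientation $o'$ of the parallel is such that $(o,o')$ extends over the saddles, and $o'$ is balanced.
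So by Subsection~\ref{subsec:lee}, a class whose support contains $(o,o')$ for some $o$ and all balanced $o'$ is sent to a class with non-empty support.
For annular diagrams and a band that avoids the ray, the same holds for the complexes $\br{\,\cdot\,}_\infty$.

(1) Apply Theorem~\ref{thm:discs} with $L=\varnothing$ and $z=1$, and apply $\iota_k$ to the resulting class.
This gives a class of bidegree $(0,2r)$ for the $2r$-parallel of $T(n,k,t)$.
Its support contains all balanced orientations, because $\alpha_0^k\circ\iota_k\simeq\varepsilon$ and $\alpha_0^k$ commutes with dots.
Take its tensor product with a non-torsion class of $P(K)$ in bidegree $(0,s_p(P(K))+1)$, and apply the observation.

(2) Let $C=B_{n,t}$.
Choose a class $z\in\Ho^0\br{P(C)}_\infty$ with non-empty support and maximal quantum degree.
Theorem~\ref{thm:discs} applies to $L=P(C)$ and $B^{2r}_{n-1,t'}$ for some $t'\ll0$.
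Let $C'$ be the planar band sum of the concentric diagrams $C$ and $B_{n-1,t'}$.
Such a band reverses the direction of the outer knot, so $C'$ has winding number $n-(n-1)=1$.
The observation yields a class in $\Ho^0\br{P(C')}_\infty$ with non-empty support and the same quantum degree as~$z$.
By Lemmas~\ref{lem:stable} and~\ref{lem:one}, for $k\gg0$ we obtain
\[
s_p(P(C_k))\leq s_p(P(C'_k))=s_p^-(P).\qedhere
\]
\end{proof}

\begin{proof}[Proof of the Main Theorem]
For each $p\in S_+\cup S_-$, fix a power $p^{i_p}>2r^2$.
By the Chinese remainder theorem, there is an integer $n\geq4$ with
\[
n\equiv0\pmod{p^{i_p}}\ \text{ for }p\in S_+,
\qquad
n\equiv1\pmod{p^{i_p}}\ \text{ for }p\in S_-.
\]
Choose $t_0$ such that Proposition~\ref{prop:congruence}(1) holds for all $t\leq t_0$, both for $n$ and the primes in $S_+$, and for $n-1$ and the primes in $S_-$.
Choose $v$ such that $s_p(P(U[v]))=s_p^+(P)$ for all $p\in S_+$.
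Choose $t\leq v+2t_0$ with $t\equiv t_0\pmod{(n-1)^2}$.
Finally, let $k$ be a multiple of $(n-1)^2$ that is so large that Proposition~\ref{prop:congruence}(2) applies to $T(n,k,t)$ for all $p\in S_-$, and that
\[
k'=\frac{kn^2+t-t_0}{(n-1)^2}
\]
is positive.
Set
\[
K=T(n,k,t)\,\#\,{-T(n-1,k',t_0)},
\]
where the minus sign denotes the mirror image with the mirrored framing.
The framing of $K$ is $kn^2+t-k'(n-1)^2-t_0=0$.

Let $p\in S_+$.
The knot $T(n-1,0,t_0)$ is $U[t_0]$, so $k'$ right-handed twists lead from $K$ to
\[
T(n,k,t-t_0)=U[v]\,\#\,T(n,k,t-t_0-v).
\]
Since $t-t_0-v\leq t_0$, Lemma~\ref{lem:twist} and Proposition~\ref{prop:congruence}(1) give
\[
s_p(P(K))\geq s_p(P(U[v]))=s_p^+(P).
\]

Let $p\in S_-$.
Apply Proposition~\ref{prop:congruence}(1) with $n-1$ in place of $n$ to the mirror image of $P(K)$, and then apply Proposition~\ref{prop:congruence}(2).
This gives
\[
s_p(P(K))\leq s_p(P(T(n,k,t)))=s_p^-(P).
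\]
In both cases, the opposite inequality holds by the definition of $s_p^\pm(P)$.
\end{proof}

\section{Satellites of infinite rank}\label{sec:rank}

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
Choose framed knots $K_1$ and $K_2$ with $s_0(P(K_1))\neq s_0(P(K_2))$.
On these two satellites, $s_p$ agrees with $s_0$ for all $p$ in a cofinite set $S$ of primes.
So
\[
s_p^+(P)>s_p^-(P)\qquad\text{for all }p\in S.
\]
The invariants $s_p/2$ are slice-torus invariants, so they all agree on quasipositive knots and on alternating knots \cite{Lew}.
Hence the differences $s_p-s_{p'}$ descend to $\Cc/\Cc_0$.

Suppose that the image of $P$ generates a subgroup of finite rank in $\Cc/\Cc_0$.
Then infinitely many such differences cannot be linearly independent on this subgroup.
So there are integers $c_p$ for $p\in S$, almost all but not all zero, such that
\[
\sum_pc_p\,s_p(P(K))=0
\]
for every Seifert-framed knot $K$.
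Apply the Main Theorem with $S_\pm=\{p\mid\pm c_p>0\}$, and apply it again with the two sets interchanged.
Subtracting the two resulting identities gives
\[
\sum_p|c_p|\,\bigl(s_p^+(P)-s_p^-(P)\bigr)=0,
\]
which is impossible.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:qp}]
We have $s_0(P(U))=0$.
For a quasipositive knot, $s_0$ is twice the slice genus, so $s_0(P(K))>0$.
Thus $P$ satisfies the hypothesis of Theorem~\ref{thm:rank}.
So does every twist of $P$, because twisting the pattern amounts to changing the framing of the companion.
\end{proof}

\end{document}
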